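\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\ms}{\operatorname{ss}}
\newcommand{\re}{\operatorname{Re}}

\title{Algebraic models of Legendrian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed Legendrian submanifold of $\R\P^{2n+1}$ can be approximated by a union of
real components of a smooth complex Legendrian subvariety of $\P^{2n+1}$.
For $n\ge 2$ the other components cannot always be removed, because the whole real locus is never loose.
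We also prove that smooth Legendrian subvarieties approximate all holomorphic Legendrian immersions of Stein manifolds.
\end{abstract}

\section{Introduction}

This article asks how many smooth Legendrian subvarieties a projective space contains.
Throughout, $m=n+1\ge 2$ and $(V,\omega)$ is the complexification of a real symplectic space $V_\R$ of dimension $2m$.

\begin{defin}
A \emph{smooth Legendrian subvariety} is a connected, closed, complex submanifold $X\subset\P(V)$
all of whose affine tangent spaces are Lagrangian.
It is \emph{real} if it is stable under conjugation.
In that case $X(\R)$ is a closed Legendrian submanifold of the contact manifold $\R\P^{2n+1}$.
\end{defin}

These varieties were first studied because of contact Fano manifolds,
whose classification has recently been announced (\cite{OAI}, \cite{HLW}; see also \cite{Fu}).
They were expected to be scarce.
Although every curve is Legendrian \cite{Br}, in higher dimensions there are Chern class obstructions \cite{LM},
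and the toric examples form a finite list apart from linear spaces \cite{Bu1}.
Buczy\'nski \cite{Bu2} then found infinitely many examples in each dimension,
by taking linear sections of Legendrian varieties with small singular locus.

One way to measure the supply is to compare it with Legendrian submanifolds in the sense of contact topology.
For manifolds with no extra structure, Nash \cite{Na} realised each closed manifold by components of a real variety,
and Tognoli \cite{To} realised it as the whole real locus.
In section \ref{approx} we prove the Legendrian version of Nash's theorem:

\begin{theo}\label{nash}
Let $L\subset\R\P^{2n+1}$ be a closed $C^\infty$ Legendrian submanifold.
\begin{itemize}
\item[(a)] There is a real smooth Legendrian subvariety $X$ such that a union of components of $X(\R)$
is arbitrarily $C^\infty$-close, and hence Legendrian isotopic, to $L$.
For $n\ge3$ one can have $b_2(X)=1$.
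\item[(b)] There is a real smooth Legendrian subvariety whose real locus consists of exactly two disjoint
submanifolds, each arbitrarily $C^\infty$-close to $L$.
\end{itemize}
\end{theo}

The same construction gives a complex statement:

\begin{theo}\label{runge}
Let $f$ be a holomorphic Legendrian immersion of a connected Stein $n$-manifold $S$ into $\P^{2n+1}$,
and let $K\subset S$ be compact.
Then $f$ is a uniform limit, on a neighbourhood of $K$, of holomorphic immersions into smooth Legendrian subvarieties.
\end{theo}

The closest earlier results that we know are the Runge theorems for Legendrian curves in \cite{AFL}
and, without contact structure, the algebraic approximation theorems of \cite{DLS}.

The Legendrian version of Tognoli's theorem is false.
The obstruction is looseness in the sense of Murphy \cite{Mu}, which is recalled in definition \ref{loose}.
In section \ref{rigid} we prove:

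\begin{theo}\label{nonloose}
If $X\subset\P^{2n+1}$ is a real smooth Legendrian subvariety and $n\ge2$, then $X(\R)$ is not loose.
\end{theo}

For $n\ge 2$ every non-empty closed Legendrian submanifold is formally isotopic, in particular smoothly isotopic,
to a loose one \cite{Mu}. Hence:

\begin{cor}
For $n\ge2$, each non-empty closed Legendrian submanifold of $\R\P^{2n+1}$ is formally isotopic to one
which is not Legendrian isotopic to the real locus of any real smooth Legendrian subvariety.
In particular, the number two in theorem \ref{nash}(b) is optimal.
\end{cor}

This applies even to a linear $\R\P^n$, so the obstruction is invisible to algebraic topology.

\section{Legendrian varieties from hypersurfaces}\label{construction}

The construction below is a coisotropic reduction, as in the theory of generating families.
The observation that a reduction has no double points in the contact setting, by a dimension count,
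was made for linear sections in \cite{Bu2}.

\subsection{Conormals of rank one}

Let $Y$ be the Grassmannian of Lagrangian subspaces $\ell\subset V$.
Its tangent space at $\ell$ is the space of quadratic forms on $\ell$:
an element $a\in\mathfrak{sp}(V)$ gives the form $v\mapsto\omega(av,v)$.
We write $v^2\in T_\ell^*Y$ for evaluation at $v\in\ell$.

Let $M$ be a smooth projective variety, and put $B=M\times Y$ and $b=\dim B$. The variety
$$
\Gamma=\{(t,\ell,[v])\in B\times\P(V)\mid v\in\ell\}
$$
has dimension $b+n$, and $[v]\mapsto[v^2]$ embeds it in the contact manifold $\P(T^*B)$ of cotangent lines.
The projection $\pi\colon\Gamma\to\P(V)$ is a submersion with fibres $B_v=M\times\{\ell\mid v\in\ell\}$.
The tangent spaces of $\Gamma$ are spanned by $TM$ and $\mathfrak{sp}(V)$.
Evaluating on these vectors, we see that the contact form of $\P(T^*B)$ restricts on $\Gamma$
to the pullback of the contact form of $\P(V)$.

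For a smooth hypersurface $D=\{F=0\}\subset B$ we put
$$
X_D=\Gamma\cap\P(N_D^*).
$$
Here $F$ is a section of a line bundle $\mathcal A$.
The jet $j^1F$ induces a section $s_F$ of the bundle $J^1\mathcal A/(\C v^2\otimes\mathcal A)$ of rank $b$ on $\Gamma$.
Its zero locus is $X_D$, and it is transverse to zero exactly where the above intersection is transverse.
These definitions and the next lemma also apply to local holomorphic sections $F$, and to $C^\infty$ functions on the real points.

\begin{lem}\label{linear}
\begin{itemize}
\item[(i)] Where $s_F$ vanishes transversally, $X_D$ is smooth of dimension $n$ and $\pi|_{X_D}$ is a Legendrian immersion.
\item[(ii)] This happens at $(y,[v])\in X_D$ if the critical point $y$ of $F|_{B_v}$ is non-degenerate.
\end{itemize}
\end{lem}

\begin{proof}
Let $\xi$ be the contact hyperplane of $\P(T^*B)$ at the given point.
Put $C=T\Gamma\cap\xi$, and let $P\subset\xi$ be the tangent space of $\P(N_D^*)$, which is Lagrangian.
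The symplectic form on $C$ is a pullback by $\pi$, so $\ker d\pi\subset C^\perp$.
Both spaces have dimension $b-n-1$, so they are equal.
Transversality means $C+P=\xi$, which is therefore equivalent to $\ker d\pi\cap P=0$.
Since $X_D$ is tangent to $\xi$, this gives (i).

The covector $v^2$ annihilates $TB_v$ along the whole of $B_v$.
Differentiating this, we find that a vector in $\ker d\pi\cap P$ lies in the kernel of the Hessian of $F|_{B_v}$.
This gives (ii).
\end{proof}

\begin{prop}\label{bertini}
Consider a linear system which surjects onto $J^1_y\mathcal A\oplus J^1_{y'}\mathcal A$ for all $y\ne y'$,
for instance the forms of degree $e\ge3$ for an embedding $B\subset\P^r$.
For general $F$ in this system, $D$ is smooth, $s_F$ is transverse to zero, and $\pi$ embeds $X_D$ in $\P(V)$.
\end{prop}

\begin{proof}
The first two claims follow from Bertini's theorem.
The pairs of distinct points of $\Gamma$ with the same image under $\pi$ form a variety of dimension
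$2(b+n)-(2n+1)=2b-1$.
The two points of a pair lie over different points of $B$, so the vanishing of $s_F$ at both imposes $2b$ conditions.
Thus $\pi|_{X_D}$ is injective for general $F$. It is an immersion by lemma \ref{linear}.
\end{proof}

\subsection{Topology}

\begin{prop}\label{lefschetz}
Let $F$ be a general form of degree $e\ge3$ on $B\subset\P^r$. Then $X_D$ is non-empty and connected.
If $B=Y$ in its Pl\"ucker embedding and $n\ge3$, then $b_2(X_D)=1$ and $\pi_1(X_D)=\Z/\gcd(2,e)$.
\end{prop}

\begin{proof}
Let $\Gamma^\circ\subset J^1\cO_B(e)$ be the set of non-zero elements of the lines $\C v^2\otimes\cO(e)$.
It is a $\C^*$-bundle over $\Gamma$, and its union with the zero section is closed.
There is a surjection $\eta\colon\cO_B(e-1)^{r+1}\to J^1\cO_B(e)$ which sends the partial derivatives of $F$ to $j^1F$.
So $W=\eta^{-1}(\Gamma^\circ)$ is an affine bundle over $\Gamma^\circ$, and $\dim W=n+r+1$.

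Embed the total space of $\cO_B(e-1)^{r+1}$ in a projective space by the monomials of degree $e-1$ and the fibre coordinates.
The graphs of tuples $f=(f_0,\dots,f_r)$ of forms of degree $e-1$ are then cut out by a dense open set of linear
subspaces of codimension $r+1$.
The Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM} says that,
for general $f$, the pair $(W,W\cap\operatorname{graph}f)$ is $n$-connected.

The tuples for which $\eta(f)$ is nowhere zero and transverse to $\Gamma^\circ$ form a Zariski open set.
Over it the intersections form a smooth proper family, so they are isotopic in $W$.
This set contains the gradient of $F$, whose intersection is $X_D$.
Hence $(\Gamma^\circ,X_D)$ is $n$-connected.

If $B=Y$, then $\Gamma$ is simply connected, and $H^2(\Gamma,\Z)$ has a basis formed by the Pl\"ucker class $\lambda$
and the hyperplane class $h$.
The bundle $\Gamma^\circ$ has Chern class $e\lambda-2h$, and the last claim follows.
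\end{proof}

\section{Approximation}\label{approx}

Let $x=[v]$ be a point of a real or holomorphic Legendrian submanifold, and let $T_x$ be the affine tangent space there.
The Lagrangian subspaces $\ell$ with $\ell\cap T_x=\langle v\rangle$ form an affine space of dimension $n(n+1)/2$.
The resulting affine bundle has a section $x\mapsto\ell(x)$, which can be chosen holomorphic in the Stein case.

Take a non-zero tangent vector at $x$, represented by $\dot v\in T_x$.
The corresponding derivative $\dot\ell$ is a symmetric form on $\ell$ with $\dot\ell(v,w)=\omega(\dot v,w)$.
We have $\omega(\dot v,v)=0$ and $\dot v\notin\ell$, whereas the forms tangent to $B_v$ have $v$ in their kernel.
Therefore any map $\sigma=(g,\ell)$ to $B$ has the following property:
\begin{itemize}
\item[($\star$)] $\sigma$ is an immersion, $v^2$ is conormal to it, and the image of $d\sigma$ meets $TB_v$ only in zero.
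\end{itemize}

\subsection{Proof of theorem \ref{nash}}

\begin{proof}
\emph{Step 1 - a $C^\infty$ equation.}
We first make $\sigma\colon L\to B(\R)$ an embedding.
For $n=1$ take $M=\P(V)$, with $g$ the inclusion. For $n\ge2$ let $M$ be a point.
Given $x\ne x'$, the Lagrangian subspaces containing both depend on at most $n(n-1)/2$ parameters.
So the condition $\ell(x)=\ell(x')$ has codimension at least $n(n+3)/2>2n$, and a general section $\ell$ is injective.

By ($\star$) there is a function $F_0$ on $B(\R)$ which vanishes on $\sigma(L)$ and has differential $v^2/|v|^2$ there.
Near $\sigma(L)$, add to it a large multiple of the squared distance to $\sigma(L)$.
By ($\star$) again, the Hessian of $F_0|_{B_v}$ at $\sigma([v])$ becomes positive definite for all $[v]\in L$.
By lemma \ref{linear}, $s_{F_0}$ vanishes transversally along $\tilde L=\{(\sigma(x),x)\}$.
A non-zero differential determines $[v]$, so $s_{F_0}$ has no other zeros over a small compact neighbourhood $U$ of $\sigma(L)$.

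\emph{Step 2 - part (a).}
Embed $B$ in $\P^r$ over $\R$, with coordinates $z$.
By the Weierstrass theorem, $F_0$ is a $C^\infty$-limit of functions $F/|z|^e$, where $F$ is a real form of even degree $e\ge4$.
Real forms are Zariski dense, so we can take $F$ general in the sense of propositions \ref{bertini} and \ref{lefschetz}.
Then $X=\pi(X_D)$ is a real smooth Legendrian subvariety, with $b_2(X)=1$ if $n\ge3$.
By transversality, a union of components of $X_D(\R)$ is close to $\tilde L$.

\emph{Step 3 - part (b).}
Choose $\beta\colon B(\R)\to[-1,1]$, equal to $1$ near $\sigma(L)$ and negative outside $U$. For small $\delta>0$ put
$$
G(t,y)=F_0(y)+\delta\bigl(t^3-3\beta(y)t\bigr).
$$
For large $T$ we have $G(-T,\cdot)<0<G(T,\cdot)$.
Extend $G$ from $[-T,T]\times B(\R)$ to $\R\P^1\times B(\R)$ so that $\partial_tG\ne0$ at all new zeros.

We now apply the construction to $\P^1\times B$.
At a zero of $s_G$ we have $G=\partial_tG=0$, hence $t^2=\beta(y)$ and $y\in U$.
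There $j^1G$ differs from $j^1F_0$ by $O(\delta)$.
So for small $\delta$ the point $y$ lies in the interior of $\{\beta=1\}$, and $t=\pm1$.
Thus the zeros of $s_G$ are those of $s_{F_0-2\delta}$ and $s_{F_0+2\delta}$ near $\tilde L$, placed at $t=1$ and $t=-1$.
They are transverse, because $\partial_t^2G\ne0$.
Approximating $G$ as in step 2 preserves this description of the whole real zero locus.
\end{proof}

\subsection{Proof of theorem \ref{runge}}

Positive definite forms are no longer available, and we use the factor $M$ to replace them.
For the standard facts on Stein manifolds see \cite{Fo}.

\begin{proof}
\emph{Step 1 - the choice of $M$.}
Let $\Gamma_0\subset Y\times\P(V)$ be the incidence variety.
Let $\mathcal N$ be its relative tangent bundle over $\P(V)$, and let $\cH$ be the pullback of $\cO_{\P(V)}(1)$.
On $M_0=\P^{2n+1}\times\P^n\times\Gamma_0$ put
$$
\mathcal W=(TM_0\oplus\mathcal N)^*\otimes\cH^2 .
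$$
Let $M$ be the projective completion of $\mathcal W$, with $M_0$ as the zero section.

Choose a closed embedding $j\colon S\to\C^{2n+1}$ and a very ample bundle $A_1$ on $\Gamma_0\times Y$.
Every line bundle on $S$ is generated by $n+1$ sections.
So there is $g\colon S\to\P^n$ such that $A_0=\cO(1)\boxtimes\cO(1)\boxtimes A_1$ has trivial pullback under
$$
\sigma=\bigl(j,g,(\ell,f),\ell\bigr)\colon S\to M_0\times Y\subset B.
$$
Along $\sigma$ we have $TB_v=TM_0\oplus\mathcal N\oplus\mathcal W$.
This bundle carries a non-degenerate quadratic form $Q$ with values in $\cH^2$.

\emph{Step 2 - an affine neighbourhood.}
We may assume that $K$ is connected and lies in $S_R=\{|j|<R\}$.
By Cartan's theorem B, a trivialisation of $\sigma^*A_0$ is a combination of global sections of $A_0$,
with coefficients that are entire functions on $\C^{2n+1}$.
Approximating the coefficients by polynomials, we obtain an ample divisor on $M_0\times Y$ which misses $\sigma(S_R)$.
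We add to it the hyperplane at infinity of $\P^{2n+1}$.
Let $U\subset B$ be the total space of $\mathcal W$ over the complement of this divisor.
Then $B\setminus U$ is the support of an ample divisor $\Delta$.
The part $U_R$ of $U$ over the ball of radius $R$ is Stein and Runge in $U$, and $\sigma(S_R)$ is closed in it.

\emph{Step 3 - the equation.}
By ($\star$) and theorem B, some section $F_0$ of $\cH^2$ on $U_R$ vanishes on $\sigma(S_R)$ with differential $v^2$.
Since $TB_v$ is a subbundle of the normal bundle of $\sigma(S_R)$, we can add a section vanishing to second order
so that the Hessian on $TB_v$ becomes $Q$.
By lemma \ref{linear}, $s_{F_0}$ vanishes transversally along $\tilde S=(\sigma,f)(S_R)$.

Approximate $F_0$ on compact sets by regular sections over $U$.
Each of these is a section of $\cH^2(k\Delta)$ for all large $k$, and we perturb it to a section $F$ as in proposition \ref{bertini}.
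Apply the implicit function theorem in a holomorphic tubular neighbourhood of $\tilde S$.
It shows that $X_D$ contains a small holomorphic graph over a fixed connected neighbourhood of $K$.
Composing with $\pi$, we get the required map to a component of $\pi(X_D)$.
\end{proof}

\section{Real loci are not loose}\label{rigid}

Let $C=[-1,1]^3$, with the contact form $dz-y\,dx$.
A \emph{zigzag} is a Legendrian arc $Z\subset C$ from $x=-1$ to $x=1$, otherwise in the interior,
which agrees with the $x$-axis near its ends and whose front is embedded with exactly two cusps.

\begin{defin}\label{loose}
A \emph{loose chart} for a subset $\Sigma$ of a contact $(2j+3)$-manifold is a contact embedding of
$\bigl(C\times[-3,3]^{2j},\,dz-y\,dx-p\,dq\bigr)$ under which the preimage of $\Sigma$ is $Z\times\{p=0\}$.
A Legendrian submanifold is \emph{loose} if it has a loose chart.
\end{defin}

The constant $3$ is immaterial, since a loose chart in the sense of \cite{Mu} contains charts of any size \cite[prop.~4.4]{Mu}.

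To prove theorem \ref{nonloose} we construct a sheaf whose microsupport is the cone over $X$.
Smith theory turns it into a complex whose microsupport is the cone over $X(\R)$.
A loose chart makes this impossible.

\subsection{Sheaves}

We work with complexes of sheaves over $k=\mathbb F_2$ and use the microlocal theory of \cite{KS},
which extends to unbounded complexes \cite{RS}.
We write $\ms(G)$ for the microsupport of $G$ in the cosphere bundle.
For a real manifold $N$ we embed $J^1N$ in $S^*(N\times\R)$ by $(q,p,u)\mapsto du-p\,dq$.
The translation of $u$ by $s$ is denoted by $T_s$.

Suppose that, near a point of $J^1N$, the set $\ms(G)$ is contained in the graph of $j^1f$.
Then $G$ is microlocally isomorphic there to $k_{\{u\ge f\}}\otimes\mu$, and the \emph{microstalk} $\mu$ is locally constant
along the graph \cite[prop.~6.6.1]{KS}.
If $\mu=k[-a]$, we say that $G$ is simple \emph{of degree} $a$. We need four standard facts.

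\begin{itemize}
\item[(S1)] \cite[\S5.2]{KS}.
If $\ms(G)\subset J^1N$ over a box $U\times I$, then $R\Gamma(U\times I,G)$ does not change when $I$ is replaced by an upper subinterval.
So each stalk maps to the stalks below it.
If the front is finite over $N$, each stalk equals the stalk just above it.
The fibre of the map across a single smooth sheet is the microstalk.

\item[(S2)] \cite{GKS}.
A compactly supported contact isotopy $\varphi_t$ of the cosphere bundle deforms $G$ in a family $G_t$ with $\ms(G_t)=\varphi_t(\ms G)$.
Simple sheaves remain simple, and nothing changes outside a compact set.
By isotopy extension this applies to embedded Legendrian isotopies.

\item[(S3)] \cite[Parts 10 and 11]{Gu}, see also \cite{NS}.
Let $K\subset J^1N$ be a closed embedded Legendrian submanifold with zero Maslov class.
For small $s>0$ there is a bounded, compactly supported complex $G$ with $\ms(G)=K\sqcup T_sK$.
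Locally it is the fibre of the natural map $G_0\to T_sG_0$, where $G_0$ is simple along $K$.

\item[(S4)] \cite[\S4.3, \S4.4]{KS}.
For $\mathcal B=k_{\{u\ge h\}}$ on a box $W$, there is Sato's triangle
$$
R\Gamma(W,G_{\{u>h\}})\to R\!\operatorname{Hom}(\mathcal B,G|_W)\to R\Gamma\bigl(S^*W,\mu hom(\mathcal B,G)\bigr).
$$
\end{itemize}

\subsection{A sheaf on the complex cone}

From now on $X$ is as in theorem \ref{nonloose}, so $m\ge3$.
The Lagrangian subspaces meeting $X$ form a proper subvariety of $Y$, so some real one does not meet $X$.
Choose real Darboux coordinates $(q,p)$ in which this subspace is $\{q=0\}$.
Then the projection $q\colon\hat X\to\C^m$ of the affine cone is finite, say of degree $d$.
On $\hat X$ we have $p\,dq=d(\frac12pq)$. Hence
$$
\Lambda=\bigl\{(q,\re(p\,dq),\tfrac12\re pq)\bigm|(q,p)\in\hat X\setminus0\bigr\}
$$
is a Legendrian submanifold of the real jet space $J^1(\C^m)$.
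Its closure $\bar\Lambda$ contains one more point, the zero jet at the origin.
Its front lies in a region $|u|\le c|q|^2$.
Away from the branch locus, the front consists of the graphs of $d$ pluriharmonic functions $u_1,\dots,u_d$, homogeneous of degree two.

\begin{prop}\label{sheaf}
There is an $\R$-constructible sheaf $\cF$ on $\C^m\times\R$, equivariant under conjugation,
which is simple along $\Lambda$ and has $\ms(\cF)=\bar\Lambda$.
\end{prop}

This is an analogue of a case of the codimension three theorem of Kashiwara and Vilonen \cite{KV}.
We need coefficients in $\mathbb F_2$, so we give a direct proof.
It follows Guillermou's method \cite{Gu} of moving a second copy of the Legendrian to infinity.
Here the copy has to cross Reeb chords, and the complex structure is what makes this possible.

\begin{proof}
\emph{Step 0 - notation.}
To obtain equivariance we work on
$$
E=\bigl((\C^m\setminus0)\times S^2\bigr)\big/\bigl((q,\theta)\sim(\bar q,-\theta)\bigr).
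$$
Let $\rho$ be a smooth function on $E$ which is a positive definite real quadratic form in $q$ for each $\theta$.
Put $N=\{\rho=1\}$.
The Legendrian $\Lambda\times S^2$ descends to $J^1E$, and it is invariant under $(q,u)\mapsto(tq,t^2u)$ for $t>0$.
So it corresponds to a closed, connected, embedded Legendrian submanifold $K\subset J^1N$.

Let $K^0\subset K$ be the locus where the projection to $N$ is a local diffeomorphism.
Its complement has real codimension at least two.
Hence $K^0$ is connected and $\pi_1(K^0)\to\pi_1(K)$ is onto.
In particular the Maslov class of $K$ is zero.

\emph{Step 1 - chords have index at least $m$.}
A \emph{chord} of length $r>0$ is a point of $K\cap T_rK$.
By Euler's identity it is given by $(q,\theta)\in N$ and two points $(q,p),(q,p')\in\hat X$ with
\begin{equation}\label{chord}
\re\bigl((p-p')\,dq\bigr)=r\,d\rho .
\end{equation}
Call $q$ \emph{ordinary} if it is outside the branch locus and the values $u_i(q)$ are distinct.
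The other points form a nowhere dense semialgebraic set.

The data in (\ref{chord}), including $r$, depend on $2m+2$ parameters, and there are $2m+2$ equations.
Within a finite dimensional family of functions $\rho$, we can vary $d\rho$ in all directions at every point.
By Sard's theorem we can therefore choose $\rho$ so that each chord lies over an ordinary point
and is a non-degenerate critical point of some $(u_i-u_j)|_N$, with critical value $r$.
As $K$ is compact and embedded, the lengths are bounded away from zero. So there are finitely many chords.

At a chord, the function $u_i-u_j-r\rho$ has a critical point on $E$, and the radial direction is in the kernel of its Hessian.
Its Levi form in $q$ is negative definite, because $u_i-u_j$ is pluriharmonic.
A real subspace of $\C^m$ on which the Hessian is non-negative thus contains no complex line, and has dimension at most $m$.
So the Morse index $\kappa$ of $(u_i-u_j)|_N$ satisfies
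\begin{equation}\label{index}
\kappa\ge m\ge3 .
\end{equation}

\emph{Step 2 - crossing a chord.}
Suppose that $s>0$ is not the length of a chord.
An \emph{$s$-double} is a bounded, compactly supported complex $G$ with $\ms(G)=K\sqcup T_sK$,
which is simple, of degree $0$ along $K^0$ and of degree $1$ along $T_sK^0$.
By (S3) and the connectedness of $K^0$, an $s$-double exists for small $s$.
By (S2), we can increase $s$ as long as we meet no chord.
We claim that an $(r-\epsilon)$-double $G$ yields an $(r+\epsilon)$-double, when $r$ is the length of a chord and $\epsilon$ is small.

Around the image in $N\times\R$ of each chord of length $r$ choose a box $W=U\times I$, with the boxes disjoint.
For $s$ near $r$, the box meets the front only in one sheet $u=f$ of $K$ and one sheet $u=g+s$ of $T_sK$.
We take for $U$ a Morse ball for $f-g$, so small that both sheets stay away from the ends of $I$.
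Fix a bump function $\chi\colon U\to[0,1]$ equal to $1$ near the centre, and then take $\epsilon$ small. Put
$$
h=g+r-\epsilon,\qquad h'=h+2\epsilon\chi,\qquad \mathcal B=k_{\{u\ge h\}},\qquad\mathcal B'=k_{\{u\ge h'\}} .
$$

We compute the triangle (S4). Its third term is the microstalk $k[-1]$, since $U$ is contractible.
By (S1), the direct image of $G_{\{u>h\}}$ on $U$ has zero stalks where $f\le h$,
and is a local system of rank one in degree $0$ where $f>h$.
So it is $k_{\{f>h\}}$. The set $\{f\le h\}$ is homotopy equivalent to $S^{\kappa-1}$, and therefore the first term is
$$
R\Gamma\bigl(U,\{f\le h\};k\bigr)=k[-\kappa].
$$
By (\ref{index}) it has no cohomology in degree two.
Hence the generator of the third term lifts to a morphism $\alpha\colon\mathcal B[-1]\to G|_W$.
This is a microlocal isomorphism along $j^1h$, so its cone $G_1$ has microsupport $j^1f$.

The kernel $k_{\{h\le u<h'\}}$ of $\mathcal B\to\mathcal B'$ has compact support in $W$.
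So $\alpha$ gives a global morphism $k_{\{h\le u<h'\}}[-1]\to G$.
Let $G'$ be the cone of the sum of these morphisms over all the boxes.
It agrees with $G$ outside a compact subset of the boxes, and on each box there is a triangle
$$
\mathcal B'[-1]\to G'\to G_1 .
$$
Thus $G'$ has the same microsupport and degrees as $G$, except that the sheet $h$ has been replaced by $h'$.

Regard the bump functions as one function $\chi$ on $K$, supported on the sheets $g$.
For $t\in[0,1]$, raise the front of $K$ by $r-\epsilon+2\epsilon(\chi+t(1-\chi))$.
The resulting Legendrians are close to $T_rK$, so they can meet $K$ only near the chords of length $r$.
There they coincide with $T_{r+\epsilon}K$, so they do not meet $K$ at all.
By (S2), $G'$ deforms to an $(r+\epsilon)$-double, as claimed.

\emph{Step 3 - removing the second copy.}
Take an $s$-double with $s$ very large.
Restrict it to $u<s/2$ and extend it constantly upwards.
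We get a complex with microsupport $K$, which is simple of degree $0$ and vanishes for $u\ll0$.
By (S1), its stalks over ordinary points are concentrated in degree $0$.
Every stalk equals one off the front, where the complex is locally constant. So the complex is a sheaf.

Pull it back to $(\C^m\setminus0)\times S^2\times\R$.
Its microsupport has no component along $S^2$, so it is locally constant along $S^2$ \cite[prop.~5.4.5]{KS}.
Since $S^2$ is simply connected, it is the pullback of a sheaf $\cF_0$ on $(\C^m\setminus0)\times\R$.
The deck transformation makes $\cF_0$ equivariant under conjugation.

\emph{Step 4 - the vertex.}
Let $\cF$ be the underived direct image of $\cF_0$ on $\C^m\times\R$.
It is equivariant, and it is $\R$-constructible because $\bar\Lambda$ is semialgebraic \cite[\S8.3, \S8.4]{KS}.
The set $\{q\ne0,\ u>c|q|^2\}$ is simply connected.
So $\cF$ is the constant sheaf $k^d$ on $\{u>c|q|^2\}$, and it is zero on $\{u<-c|q|^2\}$.
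Hence $\ms(\cF)$ is contained in the union of $\bar\Lambda$ and the cosphere $S_0^*$ at the origin.

On the connected set $S_0^*\setminus\{du\}$ the microstalk of $\cF$ is locally constant, so it is enough to show that it vanishes at $-du$.
There it is the fibre of the map from the stalk of $\cF$ at the origin to $R\Gamma(\Omega\cap\{u>0\},\cF)$,
where $\Omega=\{|q|<\epsilon,|u|<\epsilon\}$ is a small box.
The stalk is $\Gamma(\Omega\cap\{q\ne0\},\cF_0)$.
By (S1), restriction to the top of $\Omega$ identifies both sides with $k^d$. So the fibre is zero.
\end{proof}

\subsection{Passing to the real points}

Let $\Lambda_\R\subset J^1(\R^m)$ be the part of $\Lambda$ fixed by conjugation, and let $o$ be the zero jet at the origin.
The next lemma uses Treumann's form of Smith theory \cite{Tr}.

\begin{lem}\label{smith}
There is a complex $\cT$ on $\R^m\times\R$ with $\Lambda_\R\subset\ms(\cT)\subset\Lambda_\R\cup\{o\}$.
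\end{lem}

\begin{proof}
Conjugation acts on the restriction $\cF_\R$ of $\cF$ to $\R^m\times\R$ by an involution $\iota$.
Let $\cT$ be the Tate complex
$$
\cdots\xrightarrow{1+\iota}\cF_\R\xrightarrow{1+\iota}\cF_\R\xrightarrow{1+\iota}\cdots .
$$
Let $\varphi$ be a real analytic function near $x\in\R^m\times\R$, with $\varphi(x)=0$ and $d\varphi(x)\ne0$.
Extend it holomorphically in $q$ and take the real part $\tilde\varphi$, which is invariant under conjugation.
The complex $(R\Gamma_{\{\tilde\varphi\ge0\}}\cF)_x$ is computed by the relative cochains of a finite equivariant triangulation.
The simplices which are not fixed contribute a bounded subcomplex of free $k[\Z/2]$-modules, and this has no Tate cohomology.
Therefore $(R\Gamma_{\{\varphi\ge0\}}\cT)_x$ is the Tate complex of $(R\Gamma_{\{\tilde\varphi\ge0\}}\cF)_x$.

In particular it is zero unless $d\varphi(x)\in\Lambda_\R\cup\{o\}$.
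The complex $\cT$ is locally constant along a subanalytic stratification, so such functions detect its microsupport.
This gives the second inclusion.

At a real point where $\hat X\to\C^m$ is unramified, take $\varphi=u-u_i$.
We then get the Tate complex of $k$, which is non-zero.
Since $X$ is smooth, these points are dense in $\Lambda_\R$. This gives the first inclusion.
\end{proof}

\subsection{Proof of theorem \ref{nonloose}}

That zigzags carry no sheaves is well known, see \cite{STZ}.
We give the argument in the form that we need.

\begin{lem}\label{zigzag}
The set $\ms(\cT)\subset S^*(\R^m\times\R)$ has no loose chart.
\end{lem}

\begin{proof}
Suppose that it has one.
After changing the signs of $y,z,p$ if necessary, the chart preserves coorientations.
By the contact disc theorem \cite[\S2.6]{Ge}, a compactly supported contact isotopy takes it to the standard inclusion in $J^1(\R^m)$,
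with base coordinates $(x,q)$ and $u=z$.
We move $\cT$ accordingly, using (S2).
The part of the microsupport outside the interior of the chart projects to a closed set $\Phi\subset\R^m\times\R$ of measure zero.

We shrink the zigzag as in \cite{Mu}.
Let $\beta(q)\in[0,1]$ be a bump function on $(-3,3)^{m-1}$, equal to $1$ near $0$, with $|d\beta|<1$.
For $0<\delta_0\le1$ put $\delta=1-(1-\delta_0)\beta$.
Replace the model by the Legendrian with points
$$
\bigl(\delta x,\ \delta y,\ \delta^2z,\ q,\ \delta(2z-xy)\,d\delta\bigr),\qquad(x,y,z)\in Z,
$$
prolonged along the $x$-axis.
As $\delta_0$ decreases, this is an embedded isotopy supported in a fixed compact subset of the interior of the chart.
A further small deformation of its front, independent of $\delta_0$, translates the part near the origin to a point outside $\Phi$.
For small $\delta_0$, (S2) now gives a complex whose microsupport over a small box is exactly a zigzag times a disc.

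A vertical line between the two cusps crosses three sheets.
By (S1) we obtain maps of stalks $S_3\to S_2\to S_1\to S_0$, from top to bottom.
The vertical segment from $S_2$ to $S_0$ can be slid past one cusp, with its ends off the front, until it misses the front.
So $S_2\to S_0$ is an isomorphism. Using the other cusp, so is $S_3\to S_1$.
Hence all three maps are isomorphisms.
The three sheets then have zero microstalks and are not in the microsupport, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{nonloose}]
We turn a loose chart for $X(\R)$ into one for $\ms(\cT)$.
Let $\alpha$ be the restriction of $\frac12(p\,dq-q\,dp)$ to the unit sphere of $V_\R$.
Let $R_t$ be its Reeb flow, and let $\tilde L$ be the preimage of $X(\R)$ in the sphere.

On $(V_\R\setminus0)\times\R\subset J^1(\R^m)$ write $(q,p)=w/\sqrt s$ with $|w|=1$ and $s>0$, and put $u'=u-\frac12pq$.
The contact structure is then $\ker(\alpha-s\,du')$.
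By lemma \ref{smith}, $\ms(\cT)$ is given here by $w\in\tilde L$ and $u'=0$.
The diffeomorphism $(w,s,u')\mapsto(R_{su'}w,s,u')$ fixes this set and pulls the contact form back to $\alpha+u'\,ds$.

A loose chart for $X(\R)$ lifts to a loose chart $\psi$ for $\tilde L$.
We have $\psi^*\alpha=\gamma\alpha_0$, where $\alpha_0$ is the model form and $\gamma$ has no zeros.
The embedding
$$
(a,q',p')\mapsto\bigl(\psi(a),\ q'+4,\ -\gamma(a)p'\bigr),\qquad q',p'\in[-3,3],
$$
pulls $\alpha+u'\,ds$ back to $\gamma\,(\alpha_0-p'\,dq')$.
So it is a loose chart for $\ms(\cT)$, contrary to lemma \ref{zigzag}.
\end{proof}

\subsection{Some comments}

For $n\ge3$ and odd $e\ge3$, proposition \ref{lefschetz} gives simply connected smooth Legendrian $n$-folds with Picard group $\Z$.
They contain no lines, because $2h=e\lambda$ on them.

The toric varieties of \cite{Bu1} also fit into section \ref{construction}.
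Split $V$ into $m$ symplectic planes with coordinates $(x_i,y_i)$, and replace $Y$ by $(\P^1)^m$.
For the binomial hypersurface $\prod(x_i/y_i)^{a_i}=\mathrm{const}$, the conormal condition says that the vector $(x_iy_i)$
is proportional to $(a_i)$.
These are the equations satisfied by the torus orbits found there.

Finally, we have not characterised the Legendrian submanifolds which are isotopic to a whole real locus.
Theorem \ref{nash}(b) supplies many of them, and lemma \ref{smith} gives a necessary condition.
We do not know whether that condition is sufficient.

\end{document}
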